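\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{On the maximum of Erd\H{o}s--Szekeres products with distinct exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a set $A$ of $n$ positive integers, let $\|P_A\|$ be the maximum of
$P_A(\alpha)=\prod_{a\in A}2\lvert\sin\pi a\alpha\rvert$. The choice $A=\{1,\ldots,n\}$ gives the Sudler product. We prove that
$\|P_A\|\gs\exp\big(n^{c/(\log\log N)^6}\big)$ whenever $A\subseteq\{1,\ldots,N\}$. Thus the stretched exponential growth asked for by Erd\H{o}s, which fails when exponents may be repeated, holds for distinct exponents of quasi-polynomial size up to a power of $\log\log n$ in the top exponent. With no restriction on the size of the exponents we obtain $\|P_A\|\gs\exp\exp\big(c(\log n)^{2/13}\big)$. Both bounds follow from a general theorem about majorants of exponential sums.
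\end{abstract}

\maketitle

\section{Introduction and statement of results}

For a finite set $A$ of positive integers and $\alpha\in\mathbb{R}$, put
\[
P_A(\alpha):=\prod_{a\in A}2\lvert\sin\pi a\alpha\rvert,\qquad
\|P_A\|:=\max_{\alpha}P_A(\alpha)=\max_{|z|=1}\prod_{a\in A}|1-z^a|.
\]
When $A=\{1,\ldots,n\}$, this is the Sudler product. Its maximum grows like $C^{n+o(n)}$ with $C\approx1.22$, by the work of Sudler \cite{sudler} and Wright \cite{wright}. Its extreme values at a fixed quadratic irrational were investigated by Grepstad, Kaltenb\"ock and Neum\"uller \cite{gkn}, by Aistleitner, Technau and Zafeiropoulos \cite{atz} and by Hauke \cite{hauke}. All of these questions go back to one paper of Erd\H{o}s and Szekeres \cite{es}. The main problem of that paper is to determine how small the maximum can be made by choosing other exponents, that is, to estimate
\[
f(n):=\min_{1\ls a_1\ls\ldots\ls a_n}\ \max_{|z|=1}\prod_{i=1}^n|1-z^{a_i}|.
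\]
Following Bourgain and Chang \cite{bc}, we write $f_*(n):=\min_{|A|=n}\|P_A\|$ for the same minimum taken over distinct exponents.\vspace{3mm}

Erd\H{o}s suggested that $f(n)$ grows faster than every power of $n$, and asked whether even
\begin{equation}\label{erdos}
\log f(n)\gg n^c
\end{equation}
holds for some $c>0$; see \cite{bloom,tang}. After upper bounds of Atkinson \cite{atkinson}, Odlyzko \cite{odlyzko} and Kolountzakis \cite{kol}, Belov and Konyagin \cite{bk} refuted \eqref{erdos} by showing that $\log f(n)\ll(\log n)^4$. Their construction repeats exponents, so it leaves the question open for $f_*(n)$. In the other direction, Tang \cite{tang} recently improved the classical bound $\sqrt{2n}$ to
\begin{equation}\label{tang}
f_*(n)\gs f(n)\gs2\sqrt n\qquad(n\gs1).
\end{equation}
Much better lower bounds are available for special sets, such as the values of certain polynomials \cite{bbr} or sets with a large dissociated subset \cite{bc}. For subsets of an interval, the following is known.\vspace{3mm}

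\noindent{\bf Theorem A} (Bourgain and Chang \cite[Propositions 1.1 and 1.2]{bc}).
\begin{enumerate}
\item[(i)] For all large $N$ there is a set $A\subseteq\{1,\ldots,N\}$ of size $n\asymp N$ such that $\log\|P_A\|\ll\sqrt{n\log n}\,\log\log n$.
\item[(ii)] There is a constant $\tau>0$ such that every $A\subseteq\{1,\ldots,N\}$ of size $n>(1-\tau)N$ satisfies $\log\|P_A\|>\tau n$.
\end{enumerate}\vspace{3mm}

Part (ii) needs $A$ to fill almost the whole interval. Our main result applies to every set, and its dependence on the length of the interval is very weak.

\begin{thm}\label{main_1}
There is an absolute constant $c>0$ with the following property. Let $N\gs16$ and let $A\subseteq\{1,\ldots,N\}$ have $n\gs2$ elements. Then
\begin{equation}\label{main_N}
\log\|P_A\|\gs n^{c/(\log\log N)^6}.
\end{equation}
More generally, if no element of $A$ has more than $w$ distinct prime factors, then
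\begin{equation}\label{main_w}
\log\|P_A\|\gs n^{c/(\log(w+\log n))^6}.
\end{equation}
\end{thm}

In particular, for every fixed $\kappa$, any $n$ distinct exponents below $\exp((\log n)^{\kappa})$ satisfy
\[
\|P_A\|\gs\exp\big(n^{c(\kappa)/(\log\log n)^6}\big)
\]
for large $n$. By Theorem A (i), the exponent of $n$ here can never be replaced by a constant larger than $1/2$. Theorem \ref{main_1} still gives $\log\log\|P_A\|=(\log n)^{1-o(1)}$ when the exponents are as large as $\exp\exp((\log n)^{o(1)})$. For completely arbitrary exponents we prove the following.

\begin{thm}\label{main_2}
There is an absolute constant $c>0$ such that for all $n\gs2$,
\[
\log f_*(n)\gs\exp\big(c(\log n)^{2/13}\big).
\]
\end{thm}

\subsection{Majorants of exponential sums}
The problem is closely related to Chowla's cosine problem. If $\sum_{a\in A}\cos2\pi ax\gs-M$ for all $x$, then $\log\|P_A\|\ll M\log n$; see \cite{atkinson,bc}. Lower bounds of the form $M\gg n^c$ were first obtained by Jin, Milojevi\'c, Tomon and Zhang \cite{jmtz} and by Bedert \cite{bedert}; see Shankar \cite{shankar} for a later improvement. These results do not transfer to $P_A$, since the implication goes in the wrong direction. A bound on $\|P_A\|$ only gives a lower bound for the weighted sum of dilates
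\[
\sum_{j\gs1}\frac1j\sum_{a\in A}\cos2\pi jax,
\]
whose coefficients take many different values. The method of \cite{jmtz} needs coefficients $0$ and $1$, and the exponent in \cite{bedert} depends on the finite set from which the coefficients are drawn.

We avoid this difficulty by keeping only the information that the exponential sum has a majorant with small non-constant Fourier coefficients.

\begin{thm}\label{main_3}
Let $A\subset\Z$ be a set of $n\gs1$ integers and let $2\ls B\ls M$. Suppose that a real function $G\in L^1(\T)$ satisfies
\begin{equation}\label{majorant}
\Big\lvert\sum_{a\in A}e(ax)\Big\rvert\ls G(x)\ \text{ a.e.},\qquad
\widehat G(0)\ls M,\qquad|\widehat G(k)|\ls B\ \text{ for }k\neq0.
\end{equation}
Then
\begin{equation}\label{main_3_eq}
\log n\ll B^2\,(B+\log M)\,\min\big\{B,\sqrt{\log M}\big\}.
\end{equation}
In particular, $M\gs n^{c/B^3}$ with an absolute constant $c>0$.
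\end{thm}

For bounded $B$ this contains a polynomial bound for Chowla's problem, with a poor exponent. What matters here is that $B$ may be large and enters only polynomially. Some dependence on $B$ is necessary: for an interval $A$, the absolute value of the sum satisfies \eqref{majorant} with $B=M\asymp\log n$.

The proof combines several earlier ideas. We test $G$ against a convolution square, as Bedert does in \cite[Section 5]{bedert}; the case $\ell=1$ of Lemma \ref{test_lem} below is essentially his. We extend this so that a single test controls many measures at once. A random sign argument, familiar from the study of sign matrices \cite{lmss}, then bounds a weighted Vapnik--Chervonenkis dimension of the translates of $A$ in terms of $B$ alone, independently of $M$. From this we obtain an almost-period by Dudley's sampling argument \cite{dudley}. That small VC-dimension produces almost-periods was shown by Alon, Fox and Zhao \cite{afz} and by Sisask \cite{sisask}. Finally, we show that a very accurate almost-period is incompatible with \eqref{majorant}. The M\"obius inversion and the use of dissociated sets in Section \ref{product_sec} follow Bourgain and Chang \cite[Section 4]{bc}.

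\subsection{Directions for further research}
We do not prove $\log f_*(n)\gg n^c$. For exponents of polynomial size we miss this bound by the factor $(\log\log n)^6$ in the exponent, and for unrestricted exponents Theorem \ref{main_2} is much further from it. By \eqref{main_w}, the only sets for which our estimates are far from polynomial are those containing integers with very many prime factors.

It would be interesting to know whether \eqref{majorant} implies $M\gs n^ce^{-CB}$ with absolute constants $c,C>0$. This would give $\log\|P_A\|\gg n^{c'}$ for all exponents of quasi-polynomial size. We make no claim about $f(n)$ itself.

\subsection{Notation}
Implied constants in $\ll$ and $\mathcal{O}$ are absolute. We write $\T=\mathbb{R}/\Z$ and $e(x)=e^{2\pi ix}$, and all integrals without limits are over $\T$. For $G\in L^1(\T)$ we put $\widehat G(k)=\int G(x)e(-kx)\,\mathrm{d}x$. For a finitely supported function $g$ on $\Z$ we put
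\[
\widehat g(x)=\sum_kg(k)e(kx),\qquad\|g\|_W=\int|\widehat g|,\qquad\|g\|_2^2=\sum_k|g(k)|^2.
\]
The norm $\|\cdot\|_W$ is invariant under translations, and
\begin{equation}\label{algebra}
\|gg'\|_W\ls\|g\|_W\|g'\|_W,\qquad\|g(1-g')\|_W\ls\|g\|_W(1+\|g'\|_W).
\end{equation}
If $\nu$ is real and finitely supported, then
\begin{equation}\label{parseval}
\sum_k\nu(k)g(k+s)=\int\widehat g(x)\,\overline{\widehat\nu(x)}\,e(-sx)\,\mathrm{d}x.
\end{equation}
The indicator function of $S$ is $\one_S$, and $iU=U+\ldots+U$ is the $i$-fold sumset of $U$.

\section{Preliminaries}

\subsection{Classical tools}
We will use three standard results; the first two can be found in \cite{tv}.

The Pl\"unnecke--Ruzsa inequality says that if $U\subset\Z$ is finite and $|U-U|\ls K|U|$, then
\begin{equation}\label{plunnecke}
|iU-jU|\ls K^{i+j}|U|\qquad(i,j\gs0).
\end{equation}

A finite set $D\subset\Z$ is \emph{dissociated} if $\sum_{d\in D}\varepsilon_dd=0$ with $\varepsilon_d\in\{-1,0,1\}$ forces all $\varepsilon_d$ to vanish. For such a set, Rudin's inequality gives
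\begin{equation}\label{rudin}
\big\|\widehat{\one_D}\big\|_{L^p(\T)}\ll\sqrt{p|D|}\qquad(p\gs2).
\end{equation}

The Sauer--Shelah lemma \cite{sauer} says that if a family $\mathcal{F}\subseteq\{-1,1\}^j$ has more than $\sum_{i<q}\binom ji$ members, then there are $q$ coordinates on which the members of $\mathcal{F}$ display all $2^q$ sign patterns. Note that $\sum_{i<q}\binom ji\ls(j+1)^q$.

\subsection{Testing a majorant}
The following lemma is the only place where the bound on the non-constant coefficients of $G$ is used. It is essential that the maximum stands inside the integral, and that the main term $B$ does not grow with $\ell$.

\begin{lem}\label{test_lem}
Assume \eqref{majorant}. Let $H\subset\Z$ be finite, let $\chi_1,\ldots,\chi_\ell$ be real functions supported in $H$ with $\|\chi_j\|_2=1$, and put $\nu_j=\chi_j^2$. Then
\[
\int\big\lvert\widehat{\one_A}\big\rvert\max_{1\ls j\ls\ell}|\widehat{\nu_j}|
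\ls B+M\,|H-H|^{\ell-1}\prod_{j=1}^\ell\|\chi_j\|_W^2.
\]
\end{lem}

We will apply it to randomly chosen measures, together with an elementary inequality.

\begin{lem}\label{max_lem}
Let $Y_1,\ldots,Y_\ell$ be independent copies of a random variable $Y$ with values in $[0,1]$, and let $y=\E\max_jY_j$. Then $\E(Y-2y)_+\ls2y/\ell$.
\end{lem}

\subsection{A window with small doubling}\label{window_sec}
For Lemma \ref{test_lem} to be useful, $H-H$ must not be too large. A suitable set is provided by a variant of the Balog--Szemer\'edi--Gowers lemma in the style of Schoen \cite{schoen}.

\begin{lem}\label{bsg_lem}
Let $|A|=n\gs1$, $\|\one_A\|_W\ls M$ and $0<\eta\ls1$, and put $K=10^5M^8\eta^{-2}$. Then there are $t\in\Z$ and a subset $U$ of $X:=A\cap(A+t)$ such that
\[
|U|\gs\frac{n}{4M^2},\qquad|X\setminus U|\ls\frac\eta4|X|,\qquad|U-U|\ls K|U|.
\]
\end{lem}

Assume \eqref{majorant}. Then $\|\one_A\|_W\ls\int G\ls M$, so Lemma \ref{bsg_lem} applies. With the set $U$ it provides, define
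\[
v(k):=\frac{|\{u\in U:k+u\in2U\}|}{|U|},\qquad H:=2U-U.
\]
Then $0\ls v\ls1$, $v=1$ on $U$, and $v$ is supported in $H$. Since $v=\one_{2U}*\one_{-U}/|U|$, the Cauchy--Schwarz inequality and \eqref{plunnecke} give
\begin{equation}\label{window}
\|v\|_W\ls K,\qquad|U|\ls\|v\|_2^2\ls K^3|U|,\qquad|H-H|\ls K^6|U|.
\end{equation}
Let $\lambda$ be the probability measure $v^2/\|v\|_2^2$ on $\Z$. Each of its atoms has mass at most $1/|U|$. If $\lambda(S)>0$, we write $\lambda_S$ for $\lambda$ conditioned on $S$. We say that $S\subseteq\Z$ has \emph{complexity at most $j$} if $\|v\one_S\|_W\ls K(2M)^j$.

\begin{corollary}\label{test_cor}
In this setting, let $S_1,\ldots,S_\ell$ have complexity at most $j$ and satisfy $\lambda(S_i)\gs\theta>0$. If
$|U|\gs M\big(K^8(2M)^{2j}/\theta\big)^\ell$, then
\[
\int\big\lvert\widehat{\one_A}\big\rvert\max_{1\ls i\ls\ell}\big\lvert\widehat{\lambda_{S_i}}\big\rvert\ls2B.
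\]
\end{corollary}

The proofs of Lemmas \ref{test_lem}\,--\,\ref{bsg_lem} and Corollary \ref{test_cor} are given in Section \ref{lemma_sec}.

\section{Proof of Theorem \ref{main_3}}

The last assertion of the theorem follows from \eqref{main_3_eq}, because
\[
(B+\log M)\min\{B,\sqrt{\log M}\}\ls B\sqrt{\log M}+B\log M\ll B\log M.
\]
To prove \eqref{main_3_eq}, we fix the parameters
\[
r=\lceil25B\rceil,\qquad\eta=64^{-r},\qquad K=10^5M^8\eta^{-2},\qquad q=\lceil400B^2\rceil,
\]
\[
\ell=\Big\lceil\min\big\{\sqrt q,\,2\sqrt{\log(4qM)}\big\}\Big\rceil,\qquad
Q=\big\lceil(22qK^4/\eta)^2\big\rceil,\qquad\theta=\frac1{2(2Q)^{q+1}}.
\]
Let $t,X,U,H,v,\lambda$ be as in Section \ref{window_sec}, and put $L=B+\log M$. We have
\[
\log K\ll L,\qquad\log Q\ll L,\qquad\log(1/\theta)\ll B^2L,\qquad\ell\ll\min\{B,\sqrt{\log M}\}.
\]
Hence the logarithm of the right-hand side of
\begin{equation}\label{large_U}
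|U|\gs\max\Big\{M\Big(\frac{K^8(2M)^{2q}}{\theta}\Big)^\ell,\ \ \frac3{\theta^2},\ \ M\Big(\frac{2K^{11}(2M)^8}{\eta}\Big)^r\Big\}
\end{equation}
is $\mathcal{O}(\ell B^2L)$. As $n\ls4M^2|U|$, it suffices to show that \eqref{large_U} is false. We assume that it holds and derive a contradiction.

\subsection*{Proof overview}
Given integers $s_1,\ldots,s_j$ and a pattern $\varepsilon\in\{-1,1\}^j$, the \emph{cell} of $\varepsilon$ is the set of all $k\in\Z$ such that, for each $i$, we have $k+s_i\in A$ if and only if $\varepsilon_i=1$. By \eqref{algebra}, it has complexity at most $j$. We call the cell and its pattern \emph{heavy} if the cell has $\lambda$-measure at least $\theta$, and \emph{light} otherwise. For $d\in\Z$ let
\[
\Delta(d):=|\{k\in X:k+d\notin X\}|=|\{k\notin X:k+d\in X\}|.
\]
This is half the size of the symmetric difference of $X$ and $X+d$. Therefore
\begin{equation}\label{subadditive}
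\Delta(-d)=\Delta(d),\qquad\Delta(d+d')\ls\Delta(d)+\Delta(d').
\end{equation}
The argument has four steps.
\begin{itemize}
\item Step 1: For any $q$ shifts, at least one of the $2^q$ cells is light.
\item Step 2: For any $2Q$ shifts, at least one of the $2^{2Q}$ cells is heavy.
\item Step 3: There is an integer $d\neq0$ with $\Delta(d)\ls\eta|X|$.
\item Step 4: No such integer exists.
\end{itemize}

\subsection*{Proof of Step 1}
Suppose that all cells $S_\varepsilon$ determined by $s_1,\ldots,s_q$ are heavy, and put $\nu_\varepsilon=\lambda_{S_\varepsilon}$. By the definition of the cells,
\[
\sum_k\nu_\varepsilon(k)\one_A(k+s_i)=\frac{1+\varepsilon_i}2.
\]
We multiply by $\varepsilon_i$, sum over $i$ and average over a uniformly random $\varepsilon$. By \eqref{parseval}, this gives
\begin{equation}\label{rademacher}
\frac q2\ls\int\big\lvert\widehat{\one_A}(x)\big\rvert\;\E\big[Y(x)Z(x)\big]\,\mathrm{d}x,
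\end{equation}
where
\[
Y(x)=|\widehat{\nu_\varepsilon}(x)|\ls1,\qquad Z(x)=\Big\lvert\sum_{i=1}^q\varepsilon_ie(s_ix)\Big\rvert\ls q.
\]
Let $y(x)$ be the expected maximum of $\ell$ independent copies of $Y(x)$. By the first term in \eqref{large_U}, Corollary \ref{test_cor} applies to any $\ell$ of the cells, with repetitions allowed. Averaging over their choice yields
\begin{equation}\label{y_bound}
\int\big\lvert\widehat{\one_A}\big\rvert\,y\ls2B.
\end{equation}

Now fix $x$. We have
\[
YZ\ls2yZ+\ell\sqrt q\,(Y-2y)_++q\,\one_{\{Z>\ell\sqrt q\}}.
\]
If $\ell\gs\sqrt q$, the last term vanishes. Otherwise $\ell\gs2\sqrt{\log(4qM)}$, and Hoeffding's inequality for the real and imaginary parts shows that $\Prob(Z>\ell\sqrt q)\ls4e^{-\ell^2/4}\ls1/(qM)$. Using $\E Z\ls(\E Z^2)^{1/2}=\sqrt q$ and Lemma \ref{max_lem}, we obtain in both cases
\[
\E[YZ]\ls4\sqrt q\,y+\frac1M.
\]
Together with \eqref{rademacher}, \eqref{y_bound} and $\|\one_A\|_W\ls M$, this gives $q/2\ls8B\sqrt q+1$. That is impossible, since $q/2\gs10B\sqrt q$.

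\subsection*{Proof of Step 2}
Let $s_1,\ldots,s_{2Q}$ be given. For $0\ls j<2Q$, consider the heavy patterns with respect to $s_1,\ldots,s_j$. A restriction of a heavy pattern to some of the coordinates is again heavy, because its cell can only grow. By Step 1 and the Sauer--Shelah lemma, there are therefore at most $(j+1)^q\ls(2Q)^q$ heavy patterns of length $j$.

The empty pattern is heavy. If no pattern of length $2Q$ were heavy, every integer would lie in the cell of a light pattern obtained by appending one sign to a heavy pattern. There are at most $2(2Q)^{q+1}=1/\theta$ such cells, and each has measure less than $\theta$. This contradicts $\lambda(\Z)=1$.

\subsection*{Proof of Step 3}
Suppose that $\Delta(d)>\eta|X|$ for all $d\neq0$. Let $\Omega=U-H=2U-2U$, so that $|\Omega|\ls K^4|X|$. If $k,k'\in H$ are distinct, then at least $\Delta(k'-k)-|X\setminus U|\gs\eta|X|/2$ elements $u\in U$ satisfy $u+k'-k\notin X$. For each of them, $s=u-k\in\Omega$ satisfies
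\begin{equation}\label{separate}
k+s\in X,\qquad k'+s\notin X.
\end{equation}
So a uniformly random $s\in\Omega$ satisfies \eqref{separate} with probability at least $\gamma:=\eta/(2K^4)$.

Choose $s_1,\ldots,s_Q$ uniformly from $\Omega$ and $k,k'$ according to $\lambda$, all independently. Consider the cells determined by the $2Q$ shifts $s_i$ and $s_i-t$. By Step 2, the probability that $k$ and $k'$ lie in the same cell is at least $\theta^2$. On the other hand, $k+s\in X$ holds exactly when both $k+s$ and $k+s-t$ belong to $A$. Hence $k$ and $k'$ lie in different cells as soon as some $s_i$ satisfies \eqref{separate}. It follows that
\begin{equation}\label{collision}
\theta^2\ls\Prob(k=k')+(1-\gamma)^Q\ls\frac1{|U|}+e^{-\gamma Q}.
\end{equation}
By \eqref{large_U}, we have $1/|U|\ls\theta^2/3$. By $\log(2Q)\ls2\sqrt Q$ and the choice of $Q$,
\[
\log\frac3{\theta^2}=\log12+(2q+2)\log(2Q)\ls11q\sqrt Q\ls\gamma Q,
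\]
so also $e^{-\gamma Q}\ls\theta^2/3$. This contradicts \eqref{collision}.

\subsection*{Proof of Step 4}
Let $d\neq0$ satisfy $\Delta(d)\ls\eta|X|$. Since $X$ is a finite set of integers, $\Delta(jd)=|X|$ for all large $j$. For $1\ls i\ls r$, let $h_i$ be the first term of the sequence $d,2d,3d,\ldots$ at which $\Delta$ is at least $64^{-i}|X|$. By \eqref{subadditive} and $\eta=64^{-r}$,
\begin{equation}\label{h_i}
64^{-i}|X|\ls\Delta(h_i)\ls2\cdot64^{-i}|X|.
\end{equation}
Put $S_i=\{k\in X:k+h_i\notin X\}$. By \eqref{algebra}, $\|v\one_{S_i}\|_W\ls KM^2(1+M^2)$, so $S_i$ has complexity at most $4$. Moreover,
\[
\sum_{k\in S_i}v(k)^2\gs|S_i\cap U|\gs\Delta(h_i)-\frac\eta4|X|\gs\frac12\,64^{-i}|X|.
\]
Writing $\nu_i=\lambda_{S_i}$, we deduce from this and \eqref{window} that
\begin{equation}\label{nu_i}
\lambda(S_i)\gs\frac{\eta}{2K^3},\qquad\max_k\nu_i(k)\ls\frac{2\cdot64^i}{|X|}.
\end{equation}
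By the third term in \eqref{large_U}, Corollary \ref{test_cor} applies to $S_1,\ldots,S_r$ and gives
\begin{equation}\label{upper_levels}
\int\big\lvert\widehat{\one_A}\big\rvert\max_{1\ls i\ls r}|\widehat{\nu_i}|\ls2B.
\end{equation}
We will show that each index $i$ contributes a fixed amount to this integral.

Let $g=\one_A+\one_{A+t}$. Then $g=2$ on $X$, and $0\ls g\ls1$ outside $X$. Define $g_i(s)=\sum_k\nu_i(k)g(k+s)$. Let $z=\sum_{i<j\ls r}\xi_jh_j$ with $\xi_j\in\{-1,0,1\}$. By \eqref{subadditive} and \eqref{h_i}, $\Delta(z)\ls\frac2{63}64^{-i}|X|$. Every $k\in S_i$ satisfies $k\in X$ and $k+h_i\notin X$. So each of the conditions $k+z\notin X$ and $k+h_i+z\in X$ holds for at most $\Delta(z)$ elements $k\in S_i$. By \eqref{nu_i}, each has $\nu_i$-probability at most $4/63<1/15$. Consequently
\[
g_i(z)\gs2-\tfrac2{15},\qquad g_i(z+h_i)\ls1+\tfrac1{15},\qquad g_i(z-h_i)\ls2,
\]
and thus
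\[
\tfrac12g_i(z)-\tfrac14g_i(z+h_i)-\tfrac14g_i(z-h_i)\gs\tfrac16.
\]
We average this over independent $\xi_j$ taking the values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. By \eqref{parseval}, the result is
\begin{equation}\label{one_level}
\frac16\ls\int\widehat g\;\overline{\widehat{\nu_i}}\;\rho_i,\qquad\text{where}\quad
\rho_i(x):=\sin^2(\pi h_ix)\prod_{i<j\ls r}\cos^2(\pi h_jx).
\end{equation}
The functions $\rho_i$ are non-negative, and their sum telescopes:
\[
\sum_{i=1}^r\rho_i(x)=1-\prod_{j=1}^r\cos^2(\pi h_jx)\ls1.
\]
Summing \eqref{one_level} over $i$ and using $|\widehat g|\ls2|\widehat{\one_A}|$ and \eqref{upper_levels}, we get $r/6\ls4B$. This contradicts $r\gs25B$, and the proof of Theorem \ref{main_3} is complete.\qed

\section{Proofs of Theorem \ref{main_1} and Theorem \ref{main_2}}\label{product_sec}

Let $A$ be a set of $n\gs2$ positive integers, each with at most $w$ distinct prime factors, and put $m=\log\|P_A\|$. By \eqref{tang},
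\begin{equation}\label{m_large}
m\gs\log(2\sqrt2)>1.03,\qquad\log n\ls2m.
\end{equation}
We will apply Theorem \ref{main_3} to $A\cup(-A)$, whose exponential sum is
\[
T(x)=2\sum_{a\in A}\cos2\pi ax.
\]

\subsection*{Construction of the majorant}
The expansion $-\log(2\lvert\sin\pi x\rvert)=\sum_{j\gs1}j^{-1}\cos2\pi jx$ holds in $L^2(\T)$, so
\[
\Phi(x):=-2\log P_A(x)=\sum_{j\gs1}\frac{T(jx)}j
\]
in $L^2(\T)$. Since $\Phi\gs-2m$, we have $|\Phi|\ls\Phi+4m$. Let $\mu$ be the M\"obius function, let $\tau(j)\ll j^{1/4}$ be the number of divisors of $j$, and put $J=n^4$. Then
\[
\sum_{s\ls J}\frac{\mu(s)}s\Phi(sx)=T(x)+R(x),\qquad
R(x)=\sum_{j>J}\Big(\sum_{s\mid j,\ s\ls J}\mu(s)\Big)\frac{T(jx)}j.
\]
Applying Parseval's identity to the contribution of each $a\in A$ separately, we find
\[
\int|R|\ls\|R\|_{L^2(\T)}\ls2n\Big(\sum_{j>J}\frac{\tau(j)^2}{j^2}\Big)^{1/2}\ll nJ^{-1/4}=1.
\]
Define
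\[
G(x):=\sum_{s\ls J}\frac{\Phi(sx)+4m}s+|R(x)|.
\]
Then $|T|\ls G$ almost everywhere. As $\Phi$ has mean zero, \eqref{m_large} gives
\begin{equation}\label{G_mean}
\int|T|\ls\widehat G(0)\ll m\log n\ll m^2.
\end{equation}

\subsection*{Estimates for the non-constant coefficients}
Fix $k\neq0$. Expanding the definition of $G$, we obtain
\[
|\widehat G(k)|\ls\sum_{j\gs1,\ |k|/j\in A}\frac{\tau(j)}j+\mathcal{O}(1).
\]
The sum has at most $n$ terms, so those with $j>n^2$ contribute $\mathcal{O}(1)$. Let $\mathcal{J}$ be the set of positive integers $j\ls n^2$ with $|k|/j\in A$, and let $\mathcal{P}$ be the set of primes dividing some element of $\mathcal{J}$. Then
\begin{equation}\label{mertens}
|\widehat G(k)|\ll\prod_{p\in\mathcal{P}}\Big(1-\frac1p\Big)^{-2}\ll\big(\log(2+|\mathcal{P}|)\big)^2.
\end{equation}
The last step follows from Mertens' theorem, because for given $|\mathcal{P}|$ the product is largest when $\mathcal{P}$ consists of the smallest primes. We now bound $|\mathcal{P}|$ in two ways, and may assume that $\mathcal{P}$ is not empty.

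First, every $p\in\mathcal{P}$ divides $|k|$, and $|k|=ja$ for some $j\ls n^2$ and $a\in A$. Hence
\begin{equation}\label{primes_1}
|\mathcal{P}|\ls w+2\log_2n.
\end{equation}

Second, choose $j_1,j_2,\ldots\in\mathcal{J}$ successively so that each $j_i$ has a prime factor $p_i$ dividing none of $j_1,\ldots,j_{i-1}$, and continue as long as possible. At the end, every prime in $\mathcal{P}$ divides some $j_i$. So the set $D=\{|k|/j_1,|k|/j_2,\ldots\}\subseteq A$ satisfies $|\mathcal{P}|\ls2|D|\log_2n$.

This set is dissociated. Indeed, in a non-trivial relation $\sum_i\varepsilon_i/j_i=0$ with $\varepsilon_i\in\{-1,0,1\}$, let $i$ be the last index with $\varepsilon_i\neq0$. Then the $i$-th term would be the only one with negative $p_i$-adic valuation, which is impossible.

Let $u=2+\log(2n)$ and let $u'$ be the conjugate exponent. Since $|T|\ls2n$ and $\int|T|\gs1$, we have
\[
\|T\|_{L^{u'}(\T)}\ls(2n)^{1/u}\Big(\int|T|\Big)^{1/u'}\ll m^2
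\]
by \eqref{G_mean}. H\"older's inequality and \eqref{rudin} now give
\[
|D|=\int T\,\overline{\widehat{\one_D}}\ll m^2\sqrt{|D|\log n}.
\]
By \eqref{m_large}, we conclude that $|D|\ll m^5$ and therefore
\begin{equation}\label{primes_2}
|\mathcal{P}|\ll m^6.
\end{equation}

\subsection*{Conclusion of the proofs}
Put $\Lambda=\log(w+\log n)$. Both $\Lambda$ and $\log m$ are bounded below by a positive absolute constant, since $w\gs1$, $n\gs2$ and $m>1.03$. By \eqref{G_mean}\,--\,\eqref{primes_2}, the set $A\cup(-A)$ satisfies \eqref{majorant} with
\[
B=C_1\min\{\Lambda,\log m\}^2,\qquad M=C_2m^2,
\]
where the absolute constants $C_1$ and then $C_2$ are chosen large enough that also $2\ls B\ls M$. Note that $\log M\ll\log m$.

The last assertion of Theorem \ref{main_3} gives $\log n\ll B^3\log M\ll\Lambda^6\log m$, which is \eqref{main_w}. If $A\subseteq\{1,\ldots,N\}$, then $n\ls N$ and we may take $w=\lfloor\log_2N\rfloor$. Hence $\Lambda\ll\log\log N$, and \eqref{main_N} follows. This proves Theorem \ref{main_1}.

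If we insert $B\ll(\log m)^2$ into \eqref{main_3_eq} instead, we get
\[
\log n\ll(\log m)^4\cdot(\log m)^2\cdot(\log m)^{1/2}=(\log m)^{13/2}.
\]
This bound does not involve $w$, and Theorem \ref{main_2} follows.\qed

\section{Proofs of Lemmas \ref{test_lem}\,--\,\ref{bsg_lem} and Corollary \ref{test_cor}}\label{lemma_sec}

\subsection*{Proof of Lemma \ref{test_lem}}
Let $\mathcal{S}=\{0\}\times(H-H)^{\ell-1}$. For $s=(s_1,\ldots,s_\ell)\in\mathcal{S}$ put $\psi_s(k)=\prod_{j=1}^\ell\chi_j(k+s_j)$, and define
\[
h(x):=\Big(\sum_{s\in\mathcal{S}}|\widehat{\psi_s}(x)|^2\Big)^{1/2}.
\]
The function $h$ is continuous. It is also even, because each $\psi_s$ is real.

The map $(k,s)\mapsto(k+s_1,\ldots,k+s_\ell)$ is injective on $\Z\times\mathcal{S}$, and its image contains $H^\ell$. As every $\nu_i$ is a probability measure on $H$, it follows that for each $j$,
\begin{equation}\label{marginal}
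\sum_{s\in\mathcal{S}}e(s_jx)\,\widehat{\psi_s^2}(x)
=\sum_{k_1,\ldots,k_\ell\in H}\nu_1(k_1)\cdots\nu_\ell(k_\ell)\,e(k_jx)=\widehat{\nu_j}(x).
\end{equation}
Taking $x=0$ shows that $\int h^2=1$. Moreover $\widehat{\psi_s^2}=\widehat{\psi_s}*\widehat{\psi_s}$, so \eqref{marginal} and the Cauchy--Schwarz inequality in $s$ give
\[
|\widehat{\nu_j}(x)|\ls\int\sum_{s\in\mathcal{S}}|\widehat{\psi_s}(x')|\,|\widehat{\psi_s}(x-x')|\,\mathrm{d}x'\ls(h*h)(x)\qquad(1\ls j\ls\ell).
\]
The Fourier coefficients of $h$ are real, so those of $h*h$ are non-negative and sum to $\int h^2=1$. By \eqref{majorant},
\[
\int\big\lvert\widehat{\one_A}\big\rvert\max_j|\widehat{\nu_j}|\ls\int G\cdot(h*h)
=\sum_k\widehat h(k)^2\,\widehat G(-k)\ls B+M\Big(\int h\Big)^2.
\]
Finally, $|\widehat{\psi_s}|\ls|\widehat{\chi_1}|*\cdots*|\widehat{\chi_\ell}|$ for every $s$. Therefore $\int h\ls|\mathcal{S}|^{1/2}\prod_j\|\chi_j\|_W$, which proves the lemma.\qed

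\subsection*{Proof of Lemma \ref{max_lem}}
We may assume that $y>0$. Let $Y^*=\max_jY_j$, let $u\gs2y$, and put $p=\Prob(Y>u)$. By Markov's inequality, $(1-p)^\ell=\Prob(Y^*\ls u)\gs1/2$. Considering the event that exactly one $Y_j$ exceeds $u$, we get
\[
\Prob(Y^*>u)\gs\ell p(1-p)^{\ell-1}\gs\ell p/2.
\]
Hence
\[
\E(Y-2y)_+=\int_{2y}^\infty\Prob(Y>u)\,\mathrm{d}u\ls\frac2\ell\int_0^\infty\Prob(Y^*>u)\,\mathrm{d}u=\frac{2y}\ell,
\]
as claimed.\qed

\subsection*{Proof of Lemma \ref{bsg_lem}}
Write $A_t=A\cap(A+t)$. Then $\sum_t|A_t|=n^2$, and by H\"older's inequality
\[
\sum_t|A_t|^2=\int\big\lvert\widehat{\one_A}\big\rvert^4\gs\frac{n^3}{\|\one_A\|_W^2}\gs\frac{n^3}{M^2}.
\]
Put $\delta=\eta/(48M^2)$ and $V=\{d:|A_d|\gs\delta n\}$, so that $|V|\ls n/\delta$. Call a pair $(a,a')\in A^2$ \emph{bad} if $a-a'\notin V$, and let $b_t$ be the number of bad pairs in $A_t^2$. A pair $(a,a')\in A^2$ lies in $A_t^2$ for exactly $|A_{a-a'}|$ values of $t$. Thus $\sum_tb_t\ls\delta n^3$, and
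\[
\sum_t\Big(|A_t|^2-\frac{n|A_t|}{3M^2}-\frac{b_t}{3\delta M^2}\Big)\gs\frac{n^3}{3M^2}>0.
\]
Choose $t$ for which the summand is positive. Then $X=A_t$ satisfies $|X|>n/(3M^2)$ and $b_t\ls\eta|X|^2/16$.

Let $U$ be the set of $a\in X$ for which at most $|X|/4$ of the pairs $(a,a')$ with $a'\in X$ are bad. Then $|X\setminus U|\ls\eta|X|/4$, and so $|U|\gs3|X|/4\gs n/(4M^2)$. For any $a,a'\in U$, at least $|X|/2$ elements $z\in X$ satisfy both $a-z\in V$ and $a'-z\in V$. Hence each element of $U-U$ has at least $|X|/2$ representations as a difference of two elements of $V$. It follows that
\[
|U-U|\ls\frac{2|V|^2}{|X|}\ls\frac{18M^4}{\delta^2}|X|\ls\frac{24\cdot48^2M^8}{\eta^2}|U|\ls K|U|,
\]
which completes the proof.\qed

\subsection*{Proof of Corollary \ref{test_cor}}
We apply Lemma \ref{test_lem} to $\chi_i=v\one_{S_i}/\|v\one_{S_i}\|_2$, for which $\chi_i^2=\lambda_{S_i}$. By \eqref{window}, $\|v\one_{S_i}\|_2^2\gs\theta|U|$. So the second term in the bound of the lemma is at most
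\[
M\big(K^6|U|\big)^{\ell-1}\Big(\frac{K^2(2M)^{2j}}{\theta|U|}\Big)^\ell
\ls\frac M{|U|}\Big(\frac{K^8(2M)^{2j}}\theta\Big)^\ell\ls1.
\]
Since $B+1\ls2B$, the corollary follows.\qed

\end{document}
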